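\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{The Hartree--Fock--Bogoliubov Fermi Gas at Low Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We minimise the free energy of a spin-$\frac12$ Fermi gas over all periodic quasi-free states, keeping the direct and exchange energies and imposing no further symmetry. For small chemical potential $\mu$ and all temperatures $T\le\mu$ we prove that the minimiser is unique up to a phase, translation invariant, and of $s$-wave singlet form. Its energy gap at $T=0$ is
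\[
\Xi=\mu\left(8e^{-2}+o(1)\right)\exp\left(\frac{\pi}{2\sqrt\mu\,a}+\frac{a_0}{3a}\right),
\]
where $a<0$ is the scattering length and $a_0$ its first Born approximation. There is a sharp critical temperature $T_c$, and $\Xi/T_c$ tends to the BCS value. The interaction is a fixed stable potential whose $L^{3/2}$ norm is below the Sobolev constant.
\end{abstract}

\section{Introduction and Main Results}

A gas of spin-$\frac12$ fermions in $\R^3$ with pair potential $2V$, in a periodic quasi-free state, has the free energy per unit volume
\begin{equation}\label{eq.F}
\cF(\Gamma)=\tau\big((p^2-\mu)\gamma\big)-TS(\Gamma)+D(\rho_\gamma)-X(\gamma)+X(\alpha).
\end{equation}
This is the Hartree--Fock--Bogoliubov functional \cite{BLS}. A \emph{state} is an operator
\[
\Gamma=\begin{pmatrix}\gamma&\alpha\\ \alpha^*&1-\overline\gamma\end{pmatrix},
\qquad 0\le\Gamma\le1,\qquad \alpha(x,y)=-\alpha(y,x)^{\mathsf T},
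\]
where $\gamma$ and $\alpha$ act on $L^2(\R^3;\C^2)$ and commute with the translations of some lattice, and $\tau((1+p^2)\gamma)<\infty$. The lattice is arbitrary and may depend on the state. We write $\tau$ for the trace per unit volume, and $\rho_\gamma(x)=\tr_{\C^2}\gamma(x,x)$. The entropy is $S(\Gamma)=-\frac12\tau(\Gamma\log\Gamma+(1-\Gamma)\log(1-\Gamma))$. The direct, exchange and pairing energies in \eqref{eq.F} are given by
\[
D(f)=\frac1{|\Omega|}\iint_{\R^3\times\Omega}V(x-y)f(x)f(y)\ud x\ud y,\qquad
X(B)=\frac1{|\Omega|}\iint_{\R^3\times\Omega}V(x-y)|B(x,y)|^2\ud x\ud y,
\]
with $\Omega$ a unit cell and $|\cdot|$ the Hilbert--Schmidt norm of a $2\times2$ matrix.

The BCS functional is obtained from \eqref{eq.F} by three simplifications \cite{Leggett,HHSS,HS16}. The state is taken to be translation invariant, it is taken to be invariant under spin rotations, and the direct and exchange energies are discarded. For that functional the limit $\mu\to0$ is well understood. Hainzl and Seiringer \cite{HS08a} computed the critical temperature, and Lauritsen \cite{L} computed the energy gap. We ask whether the three simplifications are legitimate in this limit. An expansion of the energy in powers of $\mu$ cannot decide this, because the energy gained by pairing is exponentially small while the discarded terms are not.

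The closest earlier results are the following. Br\"aunlich, Hainzl and Seiringer \cite{BHS14} keep the direct and exchange terms but assume both symmetries. For suitable families of potentials whose range tends to zero, they show that these terms renormalise $\mu$, and they bound the critical temperature. Deuchert, Geisinger, Hainzl and Loss \cite{DGHL} assume spin invariance and discard the two terms. They prove translation invariance in an interval of temperatures just below the critical one. In their setting it was previously known for $\hat V\le0$ \cite{FHSS,HS16}. Spin invariance for purely attractive interactions is treated in \cite{BFJ}, the Hubbard model in \cite{BLS}, and potentials with a bound state in \cite{BHS16}. The recent derivation of the BCS functional in \cite{HP} starts from the reduced BCS Hamiltonian, which contains only the pairing interaction.

Here we remove all three simplifications, for a fixed potential and down to zero temperature.

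\begin{defn}\label{def.V}
Let $V\in L^\infty(\R^3)$ be real and radial, with $|x|^4V\in L^1(\R^3)$. We call $V$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(i)] $V$ is stable: $\iint V(x-y)f(x)f(y)\ud x\ud y\ge0$ for all $0\le f\in L^2(\R^3)$.
\item[(ii)] $\theta:=\norm{V}_{L^{3/2}}/S_3<1$, where $S_3$ is the sharp constant in $\norm{\nabla f}_2^2\ge S_3\norm{f}_6^2$.
\item[(iii)] The scattering length of $2V$, defined as in \cite{HS08a} by
\[
a=\frac1{4\pi}\big\langle |V|^{1/2},(1+B_0)^{-1}V^{1/2}\big\rangle,
\qquad B_0=V^{1/2}p^{-2}|V|^{1/2},\qquad V^{1/2}=\sgn(V)|V|^{1/2},
\]
is negative.
\end{enumerate}
We also set $a_0=\frac1{4\pi}\int V\ud x$.
\end{defn}

\noindent
Condition (ii) gives $|V|\le\theta p^2$ and $\norm{B_0}\le\theta$, so $a$ is well defined. Condition (i) gives $a_0\ge0$. Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

\begin{thm}\label{thm.main}
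Let $V$ be admissible. There is a $\mu_0>0$ such that the following hold for $0<\mu<\mu_0$.
\begin{enumerate}
\item[(a)] For each $0\le T\le\mu$ there are real radial functions $\gamma_*,\alpha_*$ such that the minimisers of $\cF$ among all states are exactly
\[
\gamma=\gamma_*(p)\,1_{\C^2},\qquad \alpha=e^{i\vartheta}\alpha_*(p)\,J,\qquad \vartheta\in\R.
\]
\item[(b)] There is a $T_c\in(0,\mu)$ such that $\alpha_*\ne0$ for $0\le T<T_c$ and $\alpha_*=0$ for $T_c<T\le\mu$.
\end{enumerate}
\end{thm}

\noindent
Integrals written without a measure are over momentum space, with respect to $(2\pi)^{-3}\mathrm dp$. We put $\hat f(p)=\int f(x)e^{-ipx}\ud x$ and $\check\varphi(x)=\int\varphi(p)e^{ipx}$. The minimiser has density $\rho=2\int\gamma_*$ and solves
\begin{equation}\label{eq.EL}
\begin{gathered}
\gamma_*=\frac12-\frac{\xi}{2K},\qquad \alpha_*=\frac{\Delta}{2K},\qquad
K=\frac{E}{\tanh(E/2T)},\qquad E=\sqrt{\xi^2+\Delta^2},\\
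\xi(p)=p^2-\mu+8\pi a_0\rho-2\widehat{V\check\gamma_*}(p),\qquad
\Delta(p)=-2\widehat{V\check\alpha_*}(p),
\end{gathered}
\end{equation}
with $K=E$ if $T=0$. The energy gap is $\Xi=\inf_pE(p)$ at $T=0$.

\begin{thm}\label{thm.gap}
Let $V$ be admissible, and let $\gamma_E$ be Euler's constant. As $\mu\to0$,
\begin{align*}
\Xi&=\mu\left(8e^{-2}+o(1)\right)\exp\left(\frac{\pi}{2\sqrt\mu\,a}+\frac{a_0}{3a}\right),\\
T_c&=\mu\left(\frac8\pi e^{\gamma_E-2}+o(1)\right)\exp\left(\frac{\pi}{2\sqrt\mu\,a}+\frac{a_0}{3a}\right).
\end{align*}
\end{thm}

\noindent
At fixed chemical potential, the direct and exchange energies thus multiply the formulas of \cite{L,HS08a} by $e^{a_0/3a}\le1$. This factor cancels in the ratio. It also disappears when $\mu$ is eliminated in favour of the density.

\begin{cor}\label{cor}
Let $V$ be admissible and let $p_F=(3\pi^2\rho)^{1/3}$, with $\rho$ the density at $T=0$. As $\mu\to0$,
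\[
\frac{\Xi}{T_c}\to\pi e^{-\gamma_E},\qquad
\Xi=p_F^2\left(8e^{-2}+o(1)\right)\exp\left(\frac{\pi}{2p_Fa}\right).
\]
\end{cor}

\noindent
The second formula is Leggett's \cite{Leggett}. We stress that our results concern quasi-free states. For the true many-body equilibrium state a further constant factor is predicted \cite{GMB}, and we prove nothing about it.

Assumption (ii) is the one used in \cite{L}. Assumption (i) is unavoidable. If it fails for some $f$, then densities of the form $\lambda f$ gain a direct energy of order $\lambda^2$ at a kinetic cost of order $\lambda^{5/3}$, and the gas collapses. In particular the hypotheses $\hat V\le0$, $\hat V(0)<0$ of \cite{L} are not available, and we assume no sign of $\hat V$. For an example, take $V=\lambda\,g*g$, where $0\ne g\in C_c^\infty$ is real and radial with $\int g\ud x=0$, and $\lambda>0$ is small. Then $\hat V\ge0$ and $4\pi a=-\langle V,p^{-2}V\rangle+O(\lambda^3)<0$. Adding a small non-negative bump gives examples with $a_0>0$.

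\section{Proof}

We build on the idea of \cite{L}. The room left in Sobolev's inequality gives a priori bounds on the minimiser. These allow one to split off a rank-one part of the Birman--Schwinger operator, as in \cite{HS08a}, although that operator depends on the unknown solution. Everything is then governed by the number
\[
m=\int\left(\frac1{K}-\frac1{p^2}\right).
\]
We first carry this out for the best symmetric state $\Gamma_*$, and find that $K+V\ge0$, with at most one soft direction.

We then compare an arbitrary state with $\Gamma_*$. The difficulty is that $m$ is of order one. The logarithm that produces pairing therefore also enters the quadratic bound on the direct and exchange energies, and this bound is not small. We remove the logarithm from these two terms by using the constraint $0\le\Gamma\le1$. No additive error is allowed in this step, since the estimate has to vanish on the whole circle of minimisers. The asymptotics are computed last.

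Throughout, $\mu$ is small and $0\le T\le\mu$. The constants $c,C>0$ depend only on $V$, and in particular not on the lattice. All error terms are uniform in $T$. We write $f\asymp g$ if $cg\le f\le Cg$.

Call a state \emph{symmetric} if it has the form $(\gamma(p)1_{\C^2},\alpha(p)J)$ with $\gamma,\alpha$ real and radial. The constraint then reads $\alpha^2\le\gamma(1-\gamma)$. Define the increasing function $\sigma$ on $[0,\frac14]$ by $\sigma(x(1-x))=-x\log x-(1-x)\log(1-x)$. For a symmetric state of density $\rho=2\int\gamma$,
\begin{equation}\label{eq.Fsym}
\frac12\cF=\int\big[(p^2-\mu)\gamma-T\sigma(\gamma-\gamma^2-\alpha^2)\big]+2\pi a_0\rho^2+\int V\big(\check\alpha^2-\check\gamma^2\big)\ud x .
\end{equation}

\begin{prop}\label{prop.apriori}
There is a minimiser $\Gamma_*$ among symmetric states. It solves \eqref{eq.EL} almost everywhere, and
\[
\int(p^2+\mu)\gamma_*\le C\mu^{5/2},\qquad |\Delta|\le C\mu^{5/4}.
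\]
The function $\xi$ vanishes on a single sphere $|p|=k_F$, where $k_F^2=\mu+O(\mu^{3/2})$. With $\omega(p)=p^2-k_F^2$,
\begin{equation}\label{eq.xi}
|\xi-\omega|\le Ck_F^3\min\{1,|\omega|\}.
\end{equation}
\end{prop}

\begin{proof}
The last term of \eqref{eq.Fsym} has modulus at most $\theta\int p^2(\alpha^2+\gamma^2)\le\theta\int p^2\gamma$. As $a_0\ge0$ and $T\le\mu$,
\[
\frac12\cF\ge\int\big[((1-\theta)p^2-\mu)\gamma-\mu\,\sigma(\gamma-\gamma^2)\big]
\ge\frac{1-\theta}2\int(p^2+\mu)\gamma-C\mu^{5/2}.
\]
In the last step we minimised pointwise and scaled $p$ by $\sqrt\mu$.

A minimising sequence therefore has a subsequence converging weakly in $L^2((1+p^2)\mathrm dp)$. Along it $\int\gamma$ converges, by tightness. The last term of \eqref{eq.Fsym} converges since $V\in L^{3/2}$. The remaining integrand $p^2\gamma-T\sigma$ is convex in $(\gamma,\alpha)$ and bounded below by a fixed integrable function, so its integral is weakly lower semicontinuous. Thus a minimiser exists. Since the vacuum has $\cF=0$, the first bound follows. The second follows from $|\Delta|^2\le4\norm{V}_{L^1}\int|V|\check\alpha_*^2\ud x\le C\int p^2\gamma_*$.

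The Fourier transform of a radial function is its integral against $j_p(x)=\frac{\sin(|p||x|)}{|p||x|}$, and
\begin{equation}\label{eq.j}
|j_p(x)-j_{p'}(x)|\le C(1+x^2)\min\{1,|p^2-p'^2|\}.
\end{equation}
Since $|\check\gamma_*|\le\rho/2\le C\mu^{3/2}$, the function $\xi-p^2+\mu$ is bounded by $C\mu^{3/2}$, and it is Lipschitz in $p^2$ with constant $C\mu^{3/2}$. This gives the claims about $\xi$.

Finally, move from $\Gamma_*$ along the segment to another symmetric state. By convexity of the entropy term, $\Gamma_*$ also minimises $\int[\xi\gamma-\Delta\alpha-T\sigma(\gamma-\gamma^2-\alpha^2)]$ with $\xi$ and $\Delta$ held fixed. Wherever $E>0$, this integrand has the unique minimiser \eqref{eq.EL}.
\end{proof}

\noindent
We need some notation for a bounded periodic operator $B$. For $k$ in the dual lattice, let $B_k(p)\in\C^{2\times2}$ be the matrix element of $B$ from momentum $p-k$ to momentum $p$, in the Bloch fibre containing both. Then $(f(p)Bg(p))_k(p)=f(p)B_k(p)g(p-k)$. For multiplication by a periodic function, the $B_k$ are its Fourier coefficients. If $\norm{B}_{\rm HS}^2:=\tau(BB^*)$ is finite, then $B(x,y)=\sum_ke^{iky}\check B_k(x-y)$, and
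\[
\tau(KBB^*)=\sum_k\norm{B_k}_K^2,\qquad X(B)=\sum_k\int V|\check B_k|^2\ud x,
\qquad\text{where}\quad \norm{\varphi}_K^2=\int K|\varphi|^2 .
\]
The quadratic form of $K+V$ is
\[
q(\varphi)=\norm{\varphi}_K^2+\int V|\check\varphi|^2\ud x .
\]
By \eqref{eq.EL} we have $(K+V)\check\alpha_*=0$, so $q(\alpha_*)=0$.

For an arbitrary state $\Gamma$ put
\[
Q=\gamma-\gamma_*,\qquad N=\Gamma(1-\Gamma),\qquad n=N_{11}=\gamma-\gamma^2-\alpha\alpha^*,\qquad n_*=\gamma_*-\gamma_*^2-\alpha_*^2 .
\]
Here the index $11$ denotes the upper left block. Note that $0\le n\le\gamma$ and $\norm{Q}\le1$. Subtracting the last two formulas gives
\begin{equation}\label{eq.constraint}
Q-\gamma_*Q-Q\gamma_*=Q^2+(n-n_*)+\alpha\alpha^*-\alpha_*^2 .
\end{equation}
The next identity is an exact form of the relative entropy inequalities of \cite{HLS,FHSS}, which are the main tool in \cite{DGHL}.

\begin{prop}\label{prop.identity}
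Every state satisfies
\[
\cF(\Gamma)-\cF(\Gamma_*)=\cG+D(\rho_\gamma-\rho)-X(Q),
\]
where
\[
\cG=\tau(KQ^2)+\sum_kq(\alpha_k)+\cR,\qquad
\cR=\tau\big(K(n-n_*)\big)-T\big(S(\Gamma)-S(\Gamma_*)\big).
\]
\end{prop}

\begin{proof}
Expanding the direct and exchange terms about $\gamma_*$, we find that the left side equals
\[
\tau(\xi Q)+D(\rho_\gamma-\rho)-X(Q)+X(\alpha)-X(\alpha_*J)-T\big(S(\Gamma)-S(\Gamma_*)\big).
\]
Since $\xi=K(1-2\gamma_*)$, the first term is $\tau(K(Q-\gamma_*Q-Q\gamma_*))$. Insert \eqref{eq.constraint} and use $\tau(K\alpha_*^2)+X(\alpha_*J)=2q(\alpha_*)=0$. The traces are finite because $K\le C(1+p^2)$ and $\gamma^2+\alpha\alpha^*\le\gamma$.
\end{proof}

\noindent
Let $\Delta_F$ be the value of $\Delta$ on the sphere $|p|=k_F$. We fix the sign of $\alpha_*$ so that $\Delta_F\ge0$. The letter $P$ denotes both the ball $\{|p|\le2k_F\}$ and its indicator function.

\begin{prop}\label{prop.m}
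If $\alpha_*\ne0$, then $\Delta_F>0$ and
\[
m=-\frac1{4\pi a}+O(\mu),\qquad |\Delta-\Delta_F|\le C\Delta_F\min\{1,|\omega|\}.
\]
If $\alpha_*=0$, then $T>0$, $m\le-\frac1{4\pi a}+C\mu$, and $q\ge0$ on real radial functions.
\end{prop}

\begin{proof}
Let $r=K^{-1}-p^{-2}$. On $P$ we have $K\ge|\omega|/2$. Outside $P$ we have $K\ge p^2/2$ and $|K-p^2|\le C\mu$. Hence $\int|r|\min\{1,|\omega|\}\le C\mu$.

Let $L_p=|V^{1/2}j_p\rangle\langle|V|^{1/2}j_p|$, and write $j_F,L_F$ when $|p|=k_F$. On radial functions,
\begin{equation}\label{eq.BS}
B:=V^{1/2}K^{-1}|V|^{1/2}=B_0+mL_F+A,\qquad A=\int r(p)\,(L_p-L_F).
\end{equation}
By \eqref{eq.j}, $\norm{A}\le C\mu$. We have placed the rank-one term on the Fermi sphere, as in \cite{FHNS,HS08b}, so that this bound needs no information about $m$. The operator $1+g(B_0+A)$ has a uniformly bounded inverse for $0\le g\le1$. So if $m$ is finite, $1+gB$ has a kernel exactly when
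\[
h(g):=1+gm\,\big\langle|V|^{1/2}j_F,(1+g(B_0+A))^{-1}V^{1/2}j_F\big\rangle
\]
vanishes. The function $h$ is real and continuous, with $h(0)=1$ and $h(1)=1+m(4\pi a+O(\mu))$.

Suppose that $\alpha_*\ne0$. Then $f=V^{1/2}\check\alpha_*$ is non-zero, $Bf=-f$, and $\Delta(p)=-2\langle|V|^{1/2}j_p,f\rangle$. If $\Delta_F$ were zero, then $L_Ff=0$. In that case $Bf=(B_0+A)f$, whether or not $m$ is finite, which forces $f=0$. Hence $\Delta_F>0$. It follows that $\inf K>0$, that $m$ is finite, and that $h(1)=0$. This gives the value of $m$. Moreover,
\[
f=\tfrac12m\Delta_F\,(1+B_0+A)^{-1}V^{1/2}j_F .
\]
Thus $\norm{f}_2\le C\Delta_F$, and \eqref{eq.j} gives the bound on $\Delta-\Delta_F$.

Suppose that $\alpha_*=0$. Let $\varphi$ be real, radial and bounded, with compact support disjoint from the Fermi sphere. On this support $n_*$ stays away from $\frac14$. For small $t$ we may therefore set $\alpha=t\varphi$ and solve $\gamma-\gamma^2=n_*+t^2\varphi^2$ with $\gamma=\gamma_*+O(t^2\varphi^2)$. This symmetric state has $\cR=0$, so Proposition~\ref{prop.identity} gives $0\le2t^2q(\varphi)+O(t^4)$. By density, $q\ge0$ on real radial functions.

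Now use \eqref{eq.BS} with $K+\varepsilon$ in place of $K$, where $0<\varepsilon\le\mu$. If $h(1)<0$, then $h(g)=0$ for some $g\in(0,1)$. This yields a real radial $\varphi\ne0$ with $(K+\varepsilon+gV)\check\varphi=0$, and then
\[
q(\varphi)\le(1-g^{-1})\int(K+\varepsilon)\varphi^2<0,
\]
a contradiction. Hence $h(1)\ge0$, and $\varepsilon\to0$ gives the bound on $m$. For $T=0$ we would have $K=|\xi|$ and $m=\infty$. So $T>0$.
\end{proof}

\noindent
In both cases $\delta:=T+\Delta_F$ lies in $(0,2\mu]$, and
\begin{equation}\label{eq.K}
K\asymp|\omega|+\delta,\qquad
m_P:=\int_P\frac1K=m+O(k_F)\le C,\qquad
\big|\gamma_*-1_{\{\omega<0\}}\big|\le C\frac{\delta^2}{K^2}.
\end{equation}
The last bound uses $K^2-\xi^2\le\Delta^2+4T^2$. For $0<s\le3k_F^2$, the shell $\{|\omega|\le s\}$ has volume $\asymp k_Fs$, and radial integration gives
\begin{equation}\label{eq.int}
\int\frac{\delta}{K^2}\le Ck_F,\qquad
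\int_{|\omega|\le s}\frac1K\le Ck_F\log\Big(2+\frac s\delta\Big),\qquad
\int_{|\omega|>s}\frac1{K^2}\le\frac{Ck_F}{s}.
\end{equation}
We can now isolate the soft direction of $q$.

\begin{prop}\label{prop.mode}
For all $\varphi$ with $\norm{\varphi}_K<\infty$,
\begin{equation}\label{eq.form}
\int|V||\check\varphi|^2\ud x\le(1-c)\norm{\varphi}_K^2+C\Big|\int_P\varphi\Big|^2 .
\end{equation}
There is a real radial function $\eta$ with
\[
\norm{\eta}_K\le C,\qquad |K\eta|\le C,\qquad K\eta\ge\tfrac12\ \text{ on }P,
\]
such that every $\varphi$ can be written as $\varphi=z\eta+\varphi'$, with $z\in\C$ and $\norm{\varphi'}_K^2\le Cq(\varphi)$. In particular $q\ge0$. Moreover, $\alpha_*=\psi_*\eta$ for some $\psi_*\in\R$.
\end{prop}

\begin{proof}
Choose a constant $\Lambda>2$ such that $K\ge\theta^{1/2}p^2$ for $|p|\ge\Lambda k_F$. Split $\varphi=\varphi_1+\varphi_2+\varphi_3$ at the radii $2k_F$ and $\Lambda k_F$. The Cauchy--Schwarz inequality and $|V|\le\theta p^2$ give
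\[
|\check\varphi_1(x)|\le\Big|\int_P\varphi\Big|+2k_F|x|\,m_P^{1/2}\norm{\varphi}_K,\qquad
|\check\varphi_2|\le Ck_F^{1/2}\norm{\varphi}_K,\qquad
\big\Vert|V|^{1/2}\check\varphi_3\big\Vert_2\le\theta^{1/4}\norm{\varphi}_K .
\]
These imply \eqref{eq.form}. Consequently
\begin{equation}\label{eq.coercive}
q(\varphi)\ge c\norm{\varphi}_K^2-C\Big|\int_P\varphi\Big|^2 .
\end{equation}

So $q$ has a unique minimiser $\eta$ on the hyperplane $\int_P\varphi=m_P$. By uniqueness it is real and radial. Comparison with $P/K$ gives $q(\eta)\le m_P+Cm_P^2\le C$, and hence $\norm{\eta}_K\le C$. The Euler--Lagrange equation is
\[
K\eta=\lambda P-\widehat{V\check\eta},\qquad \lambda\in\R .
\]
By \eqref{eq.form}, the function $\widehat{V\check\eta}$ and its gradient are bounded by $C$. Thus $K\eta$ is bounded outside $P$, and on $P$ it is constant up to $O(k_F)$. The constraint shows that $K\eta=1+O(k_F)$ on $P$.

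If $\alpha_*\ne0$, it lies in the kernel of $q$, and $\int_P\alpha_*\neq0$ by \eqref{eq.coercive}. A multiple of it is then a critical point on the hyperplane, and so equals $\eta$. If $\alpha_*=0$, then $q(\eta)\ge0$ by Proposition~\ref{prop.m}. In both cases $q(\eta)\geq 0$. Given $\varphi$, choose $z$ such that $\int_P\varphi'=0$. Then $q(\varphi)=|z|^2q(\eta)+q(\varphi')\ge c\norm{\varphi'}_K^2$.
\end{proof}

\noindent
We apply this proposition to matrix-valued functions entry by entry. From now on $\Gamma$ is a fixed, arbitrary state. The next two propositions control the right side of \eqref{eq.constraint} in terms of $\cG$.

\begin{prop}\label{prop.entropy}
We have $\tau(K(n-n_*)^2)\le C\cR$, and in particular $\cR\ge0$. Moreover, $n-n_*=U+Z$ with periodic operators satisfying
\[
0\le U\le1,\qquad \tau(KU)\le C\cR,\qquad \sum_k\Big(\int|Z_k|\Big)^2\le Ck_F\cR .
\]
\end{prop}

\begin{proof}
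If $T=0$, then $n_*=0$ and $\cR=\tau(Kn)$, and we take $U=n$. Let $T>0$, so that $n_*^{-1}=4\cosh^2(E/2T)$. Define measures $\nu_p$ of mass $2$ on $[0,\frac14]$ by
\[
\int f\ud\nu_p=\tr_{\C^2}\big(f(N)_{11}\big)_0(p).
\]
The two diagonal blocks of $\sigma(N)$ are complex conjugates of each other, so $S(\Gamma)=\tau(\sigma(N)_{11})$. A computation gives
\[
\sigma'(t)=\int_0^1\frac{2\ud u}{1-u^2+4tu^2},\qquad T\sigma'(n_*)=K .
\]
Differentiating and restricting the integral to $u>1-t$ shows that $-\sigma''(t)\ge c/t$. Therefore
\begin{equation}\label{eq.R}
\cR=T\int\!\!\int\big[\sigma(n_*)+\sigma'(n_*)(t-n_*)-\sigma(t)\big]\ud\nu_p(t)
\ge cT\int\!\!\int d_p(t)\ud\nu_p(t),
\end{equation}
where $d_p(t)=t\log(t/n_*)-t+n_*$.

Put $b(p)=e\sqrt{n_*(p)}$. We have $K\le E+2T\le CT\log(1/n_*)$, and hence $Kb\le CT$. We claim that
\begin{equation}\label{eq.scalar}
Kt\,1_{\{t\ge b\}}\le CTd_p(t),\qquad (\min\{t,b\}-n_*)^2\le2b\,d_p(t).
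\end{equation}
The first bound holds since $d_p(t)\ge\frac t2\log(1/n_*)$ for $t\ge b$. The second holds since $d_p''\ge1/b$ on $(0,b]$ and $d_p$ increases beyond $n_*$. Together they give $K(t-n_*)^2\le CTd_p(t)$. Since
\[
\sum_k|(n-n_*)_k(p)|^2\le\int(t-n_*(p))^2\ud\nu_p(t),
\]
the first claim follows from \eqref{eq.R}.

Define
\[
U=\int_0^{1/4}1_{\{b(p)\le t\}}\,\big(1_{\{N>t\}}\big)_{11}\,1_{\{b(p)\le t\}}\ud t,\qquad Z=n-n_*-U .
\]
Then $0\le U\le1$, and $\tau(KU)=\int K\int(t-b)_+\ud\nu_p(t)\le C\cR$ by \eqref{eq.scalar}. Fix $p$, and regard $b(p)$ and $n_*(p)$ as numbers. If $b(p-k)\le b(p)$, then $Z_k(p)$ is the corresponding matrix element of $(\min\{N,b(p)\}-n_*(p))_{11}$. Hence
\[
\sum_{k:\ b(p-k)\le b(p)}|Z_k(p)|^2\le\int(\min\{t,b\}-n_*)^2\ud\nu_p(t)\le2b(p)\int d_p\ud\nu_p .
\]
Since $Z$ is self-adjoint, the other matrix elements obey the same bound with the two momenta exchanged. Thus
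\[
\sum_k\int\frac{|Z_k(p)|^2}{b(p)+b(p-k)}\le\frac{C\cR}T .
\]
Finally $\int b\le C\int e^{-|\omega|/4T}\le Ck_FT$, and the Cauchy--Schwarz inequality gives the last claim.
\end{proof}

\noindent
All three terms of $\cG$ are now known to be non-negative. Next we extract a slowly varying order parameter from $\alpha$, in the spirit of \cite{FHSS}. It matters that this order parameter is bounded pointwise, and that only its modulus is compared with $\psi_*$. Set
\[
M=\exp\big(k_F^{-1/2}\big),\qquad\text{so that}\qquad k_F\log M=k_F^{1/2}.
\]
For periodic functions, $\langle f\rangle$ is the average over a cell and $\norm{f}_2^2=\langle|f|^2\rangle$. A periodic, locally trace class operator $B$ has a matrix-valued density $\varrho[B](x)=B(x,x)$, whose Fourier coefficients are $\int B_k$. We will use the pointwise bounds
\begin{equation}\label{eq.CS}
|\varrho[B_1B_2^*]|^2\le\tr\varrho[B_1B_1^*]\,\tr\varrho[B_2B_2^*],\qquad
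\tr\varrho\big[f(p)BB^*f(p)\big]\le2\norm{B}^2\int f^2 ,
\end{equation}
valid for periodic operators $B_1,B_2,B$ and real $f$.

\begin{prop}\label{prop.psi}
There is a periodic matrix-valued function $\psi(x)$ such that $\zeta=\alpha-\eta(p)\psi(x)$ and $w=\psi\psi^*-\psi_*^2$ satisfy
\[
\norm{\psi}_\infty\le M^2\delta,\qquad
\tau(K\zeta\zeta^*)\le Ck_F^{-1/2}\cG,\qquad
\norm{w}_2^2\le CM^8\delta^2k_F^{-3/2}\cG .
\]
If $\delta>M^{-5}k_F^2$, then $\psi=0$ and $w=0$.
\end{prop}

\begin{proof}
If $\delta>M^{-5}k_F^2$, then $m_P\le Ck_F^{1/2}$ by \eqref{eq.int}. As $|\int_P\varphi|^2\le m_P\norm{\varphi}_K^2$, the bound \eqref{eq.coercive} gives $q\ge c\norm{\cdot}_K^2$. Hence $\psi_*=0$, and $\psi=0$ has the required properties.

Let $\delta\le M^{-5}k_F^2$. Put $\chi=1_{\{|\omega|\le M\delta\}}$ and $\kappa=M^2\delta/k_F$. Then
\begin{equation}\label{eq.chi}
\int\chi\eta\asymp\int\frac\chi K\asymp k_F\log M=k_F^{1/2}.
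\end{equation}
Fix a smooth radial function $0\le u\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Define $\psi$ by its Fourier coefficients,
\[
\psi_k=u(k/\kappa)\,\frac{\int\chi\alpha_k}{\int\chi\eta}.
\]

\emph{The bound on $\psi$.} If $\chi(p)=1$ and $|k|\le4\kappa$, then $|\omega(p-k)|\le CM^2\delta$. Let $\chi'$ be the indicator function of this larger shell. Then $\psi\int\chi\eta$ is the convolution of $\varrho[\chi\alpha\chi']$ with a function whose $L^1$ norm is a fixed constant. By \eqref{eq.CS}, $|\varrho[\chi\alpha\chi']|\le Ck_FM^{3/2}\delta$. So $\norm{\psi}_\infty\le M^2\delta$.

\emph{The bound on $\zeta$.} Write $\alpha_k=z_k\eta+\alpha_k'$ as in Proposition~\ref{prop.mode}, with $z_k\in\C^{2\times2}$. By \eqref{eq.chi} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq.z1}
|\psi_k-u(k/\kappa)z_k|^2\le Ck_F^{-1/2}\norm{\alpha_k'}_K^2 .
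\end{equation}
Next let $|k|\ge\kappa$. The antisymmetry of $\alpha$ reads $\alpha_k(p)=-\alpha_k(k-p)^{\mathsf T}$, so
\[
z_k\,\eta(p)+z_k^{\mathsf T}\,\eta(p-k)=-\alpha_k'(p)-\alpha_k'(k-p)^{\mathsf T}.
\]
Consider the quarter of the shell $\{\chi=1\}$ on which $p\cdot k\le-|p||k|/2$. There $K(p)\le CM\delta$, while $\omega(p-k)\ge|p||k|-M\delta\ge M^2\delta/4$. Hence $K(p)\le K(k-p)$ and $|\eta(p-k)|\le\eta(p)/2$, and so
\[
\tfrac12|z_k|\,\eta(p)\le|\alpha_k'(p)|+|\alpha_k'(k-p)| .
\]
Square this, multiply by $K(p)$ and integrate over that set. By \eqref{eq.chi},
\begin{equation}\label{eq.z2}
|z_k|^2\le Ck_F^{-1/2}\norm{\alpha_k'}_K^2\qquad\text{for }|k|\ge\kappa .
\end{equation}
Since $\zeta_k=\alpha_k'+(z_k-\psi_k)\eta$, the bounds \eqref{eq.z1} and \eqref{eq.z2} give $\norm{\zeta_k}_K^2\le Ck_F^{-1/2}q(\alpha_k)$ for every $k$. Now sum over $k$.

\emph{The bound on $w$.} We have
\begin{equation}\label{eq.alpha}
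\alpha\alpha^*-\alpha_*^2=\eta w\eta+\eta\psi\zeta^*+\zeta\psi^*\eta+\zeta\zeta^* .
\end{equation}
The operator norms of $\eta\psi$ and $\zeta$ are at most $CM^2$. Using \eqref{eq.constraint}, then $K\ge c\delta$ and Proposition~\ref{prop.entropy}, we get
\[
\norm{\eta w\eta}_{\rm HS}^2\le C\Big(\norm{Q}_{\rm HS}^2+\norm{n-n_*}_{\rm HS}^2+M^4\norm{\zeta}_{\rm HS}^2\Big)\le CM^4\delta^{-1}k_F^{-1/2}\cG .
\]
On the other hand, $w_k=0$ for $|k|>4\kappa$. Restricting the integral below to $|\omega(p)|\le\delta$ therefore gives
\[
\norm{\eta w\eta}_{\rm HS}^2=\sum_k|w_k|^2\int\eta(p)^2\eta(p-k)^2\ge ck_FM^{-4}\delta^{-3}\norm{w}_2^2 .
\]
The two inequalities give the claim.
\end{proof}

\noindent
We come to the central estimate. Density fluctuations are measured by
\[
\Phi(f)=\big\langle\min\{|f|^2,k_F^3|f|\}\big\rangle ,
\]
which satisfies $\Phi(f)\le\norm{f}_2^2$ and $\Phi(f+g)\le4\Phi(f)+4\Phi(g)$. We treat diagonal and off-diagonal blocks separately, as in the proof of the Lieb--Thirring inequality at positive density \cite{FLLS}.

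\begin{prop}\label{prop.density}
For $Y=1$ and for $Y=P$ we have $\Phi(\varrho[YQY])\le Ck_F^{1/2}\cG$.
\end{prop}

\begin{proof}
Call an operator $B$ \emph{negligible} if $\Phi(\varrho[B])\le Ck_F^{1/2}\cG$. This property is preserved by adjoints and by sums of a bounded number of terms. Put
\[
s=\min\{M^4\delta,k_F^2\},\qquad \Pi_\pm=Y1_{\{\pm\omega>s\}}.
\]

\emph{Step 1: the operator $YQY-\Pi_+Q\Pi_+-\Pi_-Q\Pi_-$ is negligible.} Its components are those of $Q$, restricted to certain sets $W_k$. For $p\in W_k$, either one of $\omega(p),\omega(p-k)$ has modulus at most $s$, or the two have opposite signs. We claim that
\begin{equation}\label{eq.W}
\int_{W_k}\frac1{K(p)+K(p-k)}\le Ck_F^{1/2}.
\end{equation}
The first alternative contributes at most $Ck_F\log M$, by \eqref{eq.int}. For the second, take $k$ along the first axis and, by symmetry, assume $\omega(p)<0<\omega(p-k)$. Then
\[
|\omega(p)|+|\omega(p-k)|=k^2-2|k|p_1=:t
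\]
depends only on $p_1\in(-k_F,k_F)$. For fixed $p_1$, the condition $-t<\omega(p)<0$ confines $(p_2,p_3)$ to an area of at most $\pi t$. So the second alternative contributes at most $Ck_F$, and \eqref{eq.W} follows. Since
\[
\sum_k\int\big(K(p)+K(p-k)\big)|Q_k(p)|^2=2\tau(KQ^2),
\]
Parseval's identity and the Cauchy--Schwarz inequality complete this step.

\emph{Step 2: if $0\le H\le C$, then $\Phi(\varrho[H])\le Ck_F\,\tau(KH)$.} We use Rumin's argument \cite{Rumin}. Let $f=\tr\varrho[H]$ and $f_t=\tr\varrho[1_{\{|\omega|>t\}}H1_{\{|\omega|>t\}}]$. By \eqref{eq.CS},
\[
f^{1/2}\le f_t^{1/2}+C(k_Ft)^{1/2}\qquad\text{for }t\le k_F^2 .
\]
Thus $f_t\ge f/4$ for $t\le\min\{cf/k_F,k_F^2\}$, and
\[
\tau(|\omega|H)=\int_0^\infty\langle f_t\rangle\ud t\ge ck_F^{-1}\Phi(f).
\]
It remains to note that $|\varrho[H]|\le f$ and $|\omega|\le CK$.

\emph{Step 3: the operators $\Pi_\pm Q\Pi_\pm$ are negligible.} Let $g=\gamma_*-1_{\{\omega<0\}}$ and $\Pi=\Pi_\pm$. By \eqref{eq.constraint}, \eqref{eq.alpha} and Proposition~\ref{prop.entropy},
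\[
\pm\Pi Q\Pi=\Pi\Big[\big(Q^2+U+\zeta\zeta^*\big)+Z+(gQ+Qg)+\eta w\eta+\big(\eta\psi\zeta^*+\zeta\psi^*\eta\big)\Big]\Pi .
\]
We take the five terms in turn. Recall that either $\psi=w=0$ or $s=M^4\delta$.

In both cases $\norm{\Pi\zeta}\le1+C\norm{\psi}_\infty/s\le C$. So $H=\Pi(Q^2+U+\zeta\zeta^*)\Pi$ satisfies $0\le H\le C$ and $\tau(KH)\le Ck_F^{-1/2}\cG$. It is negligible by Step 2.

The term $\Pi Z\Pi$ is negligible by Proposition~\ref{prop.entropy} and Parseval's identity. For the third term, \eqref{eq.K} and \eqref{eq.int} give
\[
\norm{\varrho[\Pi gQ\Pi]}_2^2\le\tau(KQ^2)\int\frac{g^2}K\le Ck_F\cG .
\]

For the last two terms we may assume $s=M^4\delta$. By \eqref{eq.int}, $I:=\int\Pi\eta^2\le Ck_F/s$. Proposition~\ref{prop.psi} gives
\[
\norm{\varrho[\Pi\eta w\eta\Pi]}_2^2\le I^2\norm{w}_2^2\le Ck_F^{1/2}\cG .
\]
Combined with \eqref{eq.CS}, it also gives
\[
\norm{\varrho[\Pi\eta\psi\zeta^*\Pi]}_2^2\le2I\norm{\psi}_\infty^2\,\tau(\Pi\zeta\zeta^*)
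\le C\,\frac{k_FM^4\delta^2}{s^2}\,\tau(K\zeta\zeta^*)\le Ck_F^{1/2}\cG .\qedhere
\]
\end{proof}

\noindent
The direct and exchange terms can now be absorbed.

\begin{prop}\label{prop.min}
Every state satisfies $\cF(\Gamma)-\cF(\Gamma_*)\ge c\,\cG$. If $\cG=0$, then $\gamma=\gamma_*$ and $\alpha=e^{i\vartheta}\alpha_*J$ for some $\vartheta\in\R$.
\end{prop}

\begin{proof}
Applying \eqref{eq.form} to each $Q_k$ gives
\[
X(Q)\le(1-c)\,\tau(KQ^2)+C\norm{\varrho[PQ]}_2^2 .
\]
The ball $P$ has volume $Ck_F^3$, and $K\ge k_F^2$ outside it. Hence $\norm{\varrho[PQ(1-P)]}_2^2\le Ck_F\tau(KQ^2)$ by the Cauchy--Schwarz inequality. By \eqref{eq.CS} we have $|\varrho[PQP]|\le Ck_F^3$, so $\norm{\varrho[PQP]}_2^2\le C\Phi(\varrho[PQP])$. Proposition~\ref{prop.density} now yields
\[
X(Q)\le(1-c)\,\cG+Ck_F^{1/2}\cG .
\]

For the direct term, split $f=\rho_\gamma-\rho=\tr\varrho[Q]$ into its positive and negative parts $f_\pm$. They are locally square integrable, since $\sqrt{\rho_\gamma}\in H^1_{\rm loc}$. Stability, applied to their restrictions to large balls, gives $D(f_\pm)\ge0$. Also $f_-\le\rho\le Ck_F^3$. Distinguishing whether or not $f_+(x)\le k_F^3$, we find
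\[
f_+(x)f_-(y)\le C\min\{f(x)^2,k_F^3|f(x)|\}+C\min\{f(y)^2,k_F^3|f(y)|\}.
\]
Hence $D(f)\ge-C\norm{V}_{L^1}\Phi(f)\ge-Ck_F^{1/2}\cG$. The first claim follows from Proposition~\ref{prop.identity}.

Suppose that $\cG=0$. Then $Q=0$, $n=n_*$, and $\alpha_k=z_k\eta$ for all $k$. By antisymmetry, $z_k\eta(p)=-z_k^{\mathsf T}\eta(p-k)$. If $z_k\ne0$, the non-zero square integrable function $|\eta|$ is thus invariant under translation by $k$, so $k=0$. Moreover $z_0=-z_0^{\mathsf T}$, so $z_0=zJ$ with $z\in\C$. Finally \eqref{eq.constraint} gives $\alpha\alpha^*=\alpha_*^2$, that is, $|z|=|\psi_*|$.
\end{proof}

\noindent
As $\cF$ does not depend on a constant phase of $\alpha$, this proves Theorem~\ref{thm.main}(a). We turn to the asymptotics. Put
\[
\Xi_\mu=8e^{-2}\mu\exp\left(\frac{\pi}{2\sqrt\mu\,a}+\frac{a_0}{3a}\right),\qquad T_\mu=\frac{e^{\gamma_E}}{\pi}\,\Xi_\mu .
\]

\begin{prop}\label{prop.asymp}
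If $\alpha_*\ne0$, then $T\le(1+o(1))T_\mu$ and $\Delta_F\le(1+o(1))\Xi_\mu$. If $\alpha_*=0$, then $T\ge(1-o(1))T_\mu$. Moreover, $\Xi=(1+o(1))\Xi_\mu$.
\end{prop}

\begin{proof}
If $T>\mu^2$, then $m=o(1)$ by \eqref{eq.K} and \eqref{eq.int}. So $\alpha_*=0$ and there is nothing to prove. Let $T\le\mu^2$. Then $\delta=o(\mu)$, and \eqref{eq.K} and \eqref{eq.int} give
\begin{equation}\label{eq.rho}
\rho=\frac{k_F^3}{3\pi^2}+O(k_F\delta).
\end{equation}
By Proposition~\ref{prop.apriori}, $|\check\gamma_*(x)j_F(x)-\rho/2|\le Cx^2\mu^{5/2}$. The equation $\xi=0$ on the Fermi sphere therefore reads $\mu=k_F^2+4\pi a_0\rho+O(\mu^{5/2})$. Hence
\begin{equation}\label{eq.kF}
\frac1{k_F}=\frac1{\sqrt\mu}+\frac{2a_0}{3\pi}+o(1).
\end{equation}

Let $m_0(T,\Delta_F)$ be the integral $m$ with $\xi$ replaced by $\omega$ and $\Delta$ by the constant $\Delta_F$. By \eqref{eq.xi} and Proposition~\ref{prop.m}, this replacement multiplies $K$ by $1+O(\mu)$ on $P$. Outside $P$ it changes $K$ by $O(\mu^{5/4})$. Since $m_P\le C$,
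\[
m=m_0(T,\Delta_F)+O(\mu^{3/4})=m_0(T,\Delta_F)+o(k_F).
\]
For fixed $k_F$, the function $m_0$ is decreasing in both arguments. We use the evaluations of these explicit integrals from \cite{HS08b}, see also \cite{HS08a,L}: as $t/k_F^2\to0$,
\begin{align*}
m_0(0,t)&=\frac{k_F}{2\pi^2}\Big(\log\frac{k_F^2}{t}-2+\log8+o(1)\Big),\\
m_0(t,0)&=\frac{k_F}{2\pi^2}\Big(\log\frac{k_F^2}{t}+\gamma_E-2+\log\frac8\pi+o(1)\Big).
\end{align*}
By \eqref{eq.kF}, for each fixed $\lambda>0$ both $m_0(0,\lambda\Xi_\mu)$ and $m_0(\lambda T_\mu,0)$ equal
\[
-\frac1{4\pi a}-\frac{k_F}{2\pi^2}\big(\log\lambda+o(1)\big).
\]
Proposition~\ref{prop.m} and the monotonicity of $m_0$ now give the first two claims. They also give $\Delta_F=(1+o(1))\Xi_\mu$ at $T=0$. In that case $E=\Delta_F$ on the Fermi sphere, $E\ge(1-C\mu)\Delta_F$ on $P$, and $E\ge k_F^2$ outside $P$. So $\Xi=(1+o(1))\Delta_F$.
\end{proof}

\noindent
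It remains to show that there is only one transition. This needs an argument, because $\xi$ depends on the temperature.

\begin{prop}\label{prop.sharp}
If $\alpha_*=0$ at temperature $T_1$, then $\alpha_*=0$ at every temperature $T_2\in(T_1,\mu]$.
\end{prop}

\begin{proof}
Suppose not. In this proof the indices $1$ and $2$ label the minimisers at the two temperatures, and $\Delta_F$ refers to $T_2$. By Proposition~\ref{prop.asymp}, $T_1\asymp T_2\asymp T_\mu$ and $\Delta_F\le CT_\mu$. Put
\[
\varepsilon=T_2-T_1+\frac{\Delta_F^2}{T_\mu},\qquad
\tilde K=\frac{\xi_2}{\tanh(\xi_2/2T_1)},\qquad
\tilde\gamma=\frac12-\frac{\xi_2}{2\tilde K}.
\]
As a function of $E$ and $T$, with $y=E/2T$, the symbol $K$ satisfies
\[
\partial_TK=\frac{2y^2}{\sinh^2y},\qquad \frac{\partial K}{\partial(E^2)}\asymp\frac1K,\qquad 0\le\partial_EK\le1 .
\]
With the bound on $\Delta$ in Proposition~\ref{prop.m}, it follows that
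\[
0\le K_2-\tilde K\le C\varepsilon\,\frac{T_\mu}{K_2}\quad\text{everywhere},\qquad
K_2-\tilde K\ge c\varepsilon\quad\text{for }|\xi_2|\le T_\mu .
\]
In particular $\int|\gamma_2-\tilde\gamma|\le Ck_F\varepsilon$, by \eqref{eq.int}.

Both $\tilde\gamma$ and $\gamma_1$ are Fermi--Dirac distributions at temperature $T_1$. Interpolating linearly between $\xi_1$ and $\xi_2$ gives $\int|\tilde\gamma-\gamma_1|\le Ck_F\norm{\xi_1-\xi_2}_\infty$. By \eqref{eq.EL} we also have $\norm{\xi_1-\xi_2}_\infty\le C\int|\gamma_1-\gamma_2|$. As $k_F$ is small, these three bounds imply
\[
|\tilde K-K_1|\le\norm{\xi_1-\xi_2}_\infty\le Ck_F\varepsilon .
\]
Since $q_1\ge0$ and $q_2(\alpha_2)=0$,
\[
0\le\int(K_1-K_2)\,\alpha_2^2\le Ck_F\varepsilon\int\alpha_2^2-c\varepsilon\int_{|\xi_2|\le T_\mu}\alpha_2^2 .
\]
Both integrals on the right are $\asymp k_F\Delta_F^2/T_\mu$. The right side is therefore negative for small $\mu$, a contradiction.
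\end{proof}

\noindent
Let $T_c$ be the supremum of the temperatures in $[0,\mu]$ at which $\alpha_*\ne0$. Propositions~\ref{prop.asymp} and~\ref{prop.sharp} give Theorem~\ref{thm.main}(b) and Theorem~\ref{thm.gap}. At $T=0$ the number $\delta$ is exponentially small in $1/k_F$, so \eqref{eq.rho} gives $1/p_F=1/k_F+o(1)$. Together with \eqref{eq.kF}, this proves Corollary~\ref{cor}.

\end{document}
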